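\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Osc}{\operatorname{Osc}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bP}{\mathbf P}
\newcommand{\sa}{\mathsf a}
\newcommand{\su}{\mathsf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}

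\title[Mixing for the Boltzmann equation]{Exponential Mixing for the Randomly Forced Boltzmann Equation at Arbitrary Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a hard-sphere gas on the two-dimensional torus, stirred by a bounded random force and coupled to a weak thermostat. For every Reynolds number and all sufficiently small Knudsen numbers, we prove that the fluctuations around the Maxwellian have a unique stationary measure in the hydrodynamic range, and that they mix exponentially at a rate independent of the Knudsen number. Four forced Fourier modes suffice. As a consequence, the incompressible Navier--Stokes limit holds in law uniformly for all times, and the stationary measures converge. The main obstacle is that the noise does not control the fast acoustic modes. We show that they lose energy on average along any incompressible flow, however large.
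\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A gas that is stirred at random is expected to forget its initial state and settle into a \emph{statistical steady state}. For the two-dimensional Navier--Stokes system this is a theorem at every viscosity; see \cite{KS00,HM06,KNS20} and the monograph \cite{KS12}. The Navier--Stokes system is itself a limit of the Boltzmann equation. Under a large force, however, the known comparisons between the two hold on finite time intervals and give no information on steady states.

This paper has two aims:
\begin{enumerate}
\item To prove exponential mixing for the nonlinear Boltzmann equation with no smallness condition on the Reynolds number, that is, without relying on the stability of individual trajectories.
\item To justify the hydrodynamic limit for the statistics of the flow on the whole time axis, and in particular for the steady state.
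\end{enumerate}

\subsection{Main result}
Let $x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $v\in\mathbb R^3$. Planar vectors, including $\nabla=\nabla_x$, are viewed as vectors of $\mathbb R^3$ with zero third component. The density $F(t,x,v)$ of the gas obeys
\begin{equation}\label{boltzmann}
\partial_tF+\frac1\eps v\cdot\nabla F+\eps\,\eta(t,x)\cdot\nabla_vF=\frac{1}{\kappa\eps^2}Q(F,F)+\gamma\dvg_v(\nabla_vF+vF),
\end{equation}
where $Q$ is the symmetric bilinear operator associated with hard-sphere collisions:
\[
Q(F,F)=\int_{\mathbb R^3\times\mathbb S^2}|v-v_*|\big(F(v')F(v_*')-F(v)F(v_*)\big)\,dv_*\,d\sigma,\qquad v',v_*'=\frac{v+v_*}{2}\pm\frac{|v-v_*|}{2}\sigma .
\]
Here $\eps$ is the Mach number and $\kappa\eps$ the Knudsen number, so the Reynolds number is proportional to $1/\kappa$. The last term is a Langevin thermostat of strength $\gamma\in(0,1]$, which removes the heat produced by the force $\eta$.

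We write
\[
F=M+\eps\sqrt M\,g,\qquad M(v)=(2\pi)^{-3/2}e^{-|v|^2/2},
\]
denote by $\|\cdot\|_j$ the norm of $H^j_xL^2_v$, and work in the phase space
\[
\cH=\Big\{g\in H^4_xL^2_v:\ \iint g\sqrt M\,dv\,dx=0\Big\}.
\]
Let $\mathsf H$ be the $L^2$ space of planar divergence-free fields with zero mean. We identify $\su\in\mathsf H$ with the function $\su(x)\cdot v\sqrt M$, and let $\Pi$ be the orthogonal projection of $L^2_{x,v}$ onto $\mathsf H$. The fluid equation associated with \eqref{boltzmann} is
\begin{equation}\label{NS}
\partial_t\su+\su\cdot\nabla\su-\nu\Delta\su+\gamma\su+\nabla\mathsf p=\eta,\qquad \dvg\su=0,
\end{equation}
where $\nu$ is a universal positive multiple of $\kappa$. In \eqref{NS} we also allow $\gamma=0$.

\vspace{2mm}
Our assumptions on the force are those of the highly degenerate setting of \cite{HM06,KNS20}.

\begin{enumerate}
\item[$\mathbf{(S1)}$] (\textbf{Forced modes}) \emph{The finite set $\mathcal Z=-\mathcal Z\subset\mathbb Z^2\setminus\{0\}$ generates $\mathbb Z^2$ and contains two vectors of different lengths.}
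\end{enumerate}
For example, $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$. Let $e_1,\dots,e_D$ be an orthonormal basis of the fields in $\mathsf H$ with frequencies in $\mathcal Z$, and let $E=L^2(0,1;\operatorname{span}\{e_i\})$.

\begin{enumerate}
\item[$\mathbf{(S2)}$] (\textbf{Law of the force}) \emph{For $n\in\mathbb N_0$ and $t\in(0,1)$,
\[
\eta(n+t)=\eta_n(t),\qquad \eta_n=\sum_{j\ge1}b_j\xi_j^n\varphi_j .
\]
Here $(\varphi_j)$ is an orthonormal basis of $E$, $b_j>0$, and $B_0^2:=\sum b_j^2<\infty$. The variables $\xi_j^n$ are independent. Each has a Lipschitz density on $\mathbb R$, independent of $n$, whose support lies in $[-1,1]$ and contains $0$. Moreover, $\eta_0=\sum_i\eta^i(t)e_i$ is almost surely \emph{observable}: if $a_1,\dots,a_D$ are Lipschitz on $[0,1]$ and $\sum_ia_i\eta^i$ agrees a.e.\ with a continuous function, then $a_1=\dots=a_D=0$.}
\end{enumerate}
It is shown in \cite{KNS20} that independent random Haar series $\eta^i$ with algebraically decaying level amplitudes are observable. The size $B_0$ of the force is arbitrary.

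\vspace{2mm}
The sequences $g_n=g(n)$ and $\su_n=\su(n)$ are Markov chains. We denote by $\mathsf W_j$ the Wasserstein-1 distance for the norm $\|\cdot\|_j$.

\begin{maintheorem}
Assume $\mathbf{(S1)}$ and $\mathbf{(S2)}$, and fix any $\kappa>0$. There is $R_*>0$ with the following property. For every $R\ge R_*$ there are $\eps_0,c,C>0$ such that, whenever
\begin{equation}\label{regime}
0<\gamma\le1,\qquad 0<\eps\le\eps_0\gamma^2,
\end{equation}
the following statements hold for all $g_0\in\cH$ with $\|g_0\|_4\le R$.
\begin{enumerate}
\item[(a)] {\rm\bf Global bound.} Almost surely the solution is global, and $\sup_{t\ge0}\|g(t)\|_4\le C$.
\item[(b)] {\rm\bf Mixing.} The chain $(g_n)$ has exactly one stationary measure $\mu^{\eps,\gamma}$ concentrated on $\{\|g\|_4\le R\}$. It is concentrated on $\{\|g\|_4\le R_*\}$, and
\begin{equation}\label{mixing}
\mathsf W_4\big(\Law(g_n),\mu^{\eps,\gamma}\big)\le C\gamma^{-1}e^{-c\gamma n}\qquad\text{for all }n\in\mathbb N_0 .
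\end{equation}
\item[(c)] {\rm\bf Hydrodynamic limit for all times.} If in addition $\|g_0-\Pi g_0\|_0\le R\eps$, and $\su$ solves \eqref{NS} with $\su_0=\Pi g_0$, then
\begin{equation}\label{hydro}
\sup_{n\ge0}\mathsf W_0\big(\Law(g_n),\Law(\su_n)\big)\le C\eps\gamma^{-2}.
\end{equation}
\end{enumerate}
Moreover, $\mathsf W_0(\mu^{\eps,\gamma},\mu_\gamma)\le C\eps\gamma^{-2}$, where $\mu_\gamma$ is the unique stationary measure of $(\su_n)$. If $\gamma\to0$ and $\eps\gamma^{-2}\to0$, then $\mu^{\eps,\gamma}$ converges in $\mathsf W_0$ to the stationary measure $\mu_0$ of the Navier--Stokes system without friction.
\end{maintheorem}

\begin{remark}
We comment on the scope of the theorem.
\begin{enumerate}
\item[(1)] Some cooling is natural. Without it, the periodic Boltzmann equation has no nonzero steady solution under a nonzero divergence-free force \cite{AGK15}. By the last assertion, the thermostat can be so weak that it leaves no trace in the limit.
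\item[(2)] The order $\gamma$ of the exponent in \eqref{mixing} is sharp, because $\iint v_3F$ decays exactly like $e^{-\gamma t}$.
\item[(3)] Uniqueness is asserted among fluctuations of order $\eps$, with an arbitrarily large constant $R$. We make no claim on gases far from the Maxwellian or on three space dimensions.
\end{enumerate}
\end{remark}

\subsection{Method and ingredients}
Closeness of trajectories on finite intervals does not transfer uniqueness of a stationary measure from \eqref{NS} to \eqref{boltzmann}. One has to contract the difference of two kinetic solutions, however small it is compared with $\eps$. We split this difference into four parts and use a separate mechanism for each.

\begin{enumerate}
\item[(1)] \textbf{High frequencies and the microscopic part.} The dissipation produced by collisions saturates at frequency $1/\eps$. It still yields the asymptotic compactness estimate \eqref{AC}, uniformly in $\eps$ and $\gamma$.
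\item[(2)] \textbf{Acoustic and thermal modes.} These are not forced, and they are coupled to a large flow. We show that the terms which could feed their energy are, up to $O(\eps)$, time derivatives of quantities of size $O(\eps)$; see Lemma~\ref{lem:average}. The same cancellations give the global bound for large, ill-prepared data.
\item[(3)] \textbf{Incompressible modes.} These are contracted by shifting the noise along a control for the linearized Navier--Stokes system.
\item[(4)] \textbf{Total momentum and energy.} These relax only at rate $\gamma$. They receive the weight $1/\gamma$ in the metric, and Theorem~\ref{thm:criterion} is formulated to allow such a slow direction.
\end{enumerate}

Several of the tools have a history. The energy method in (1) rests on Kawashima's compensating function \cite{Kaw90} and the macro--micro decomposition, as in \cite{Guo06}. The use of asymptotic compactness in place of smoothing in mixing problems was developed in \cite{LWXZZ24,CXZ26}. Cancellations related to (2) are familiar from low Mach number limits \cite{LM98,Dan02,JL11}; we need them in quantitative form and for differences of solutions. Step (3) follows \cite{HM06,Shi15,KNS20}. The passage from a gradient bound to a spectral gap, and from there to stability of stationary measures, is in the spirit of \cite{HM08}.

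\vspace{2mm}
Let us finally review the kinetic literature. The incompressible Navier--Stokes limit was formulated in \cite{BGL91} and proved for smooth solutions in \cite{DEL89,BU91,Guo06}, and for renormalized solutions in \cite{GSR09}. Gallagher and Tristani \cite{GT20} obtained convergence for all times for large data in two dimensions, well prepared in the periodic case. There is no force in their work, and the solutions tend to equilibrium.

The closest result with a force is due to Briant, Debussche and Vovelle \cite{BDV19}. They allow a large non-potential force and obtain the limit on each finite time interval; reaching infinite times requires the force to decay. Long-time results for persistent forces concern time-periodic solutions under a small force in the whole space \cite{DUYZ08,DN26}. For random forces, Punshon-Smith and Smith \cite{PS18} constructed renormalized martingale solutions, and Debussche and Vovelle \cite{DV17} studied diffusion limits for linear collision operators. We know of no earlier uniqueness or mixing theorem for the spatially inhomogeneous nonlinear Boltzmann equation with a random force.

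\vspace{2mm}
Section~\ref{sec:frame} contains an abstract mixing criterion, the statements of the uniform estimates, and the proof of the Main Theorem. The estimates are proved in Section~\ref{sec:proofs}. The Appendix collects what we need about the collision operator and the Navier--Stokes system.

\vspace{2mm}
\noindent\textbf{Notation.} The torus has unit mass. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2_v$, and $(\cdot,\cdot)$ for the inner product of $L^2_{x,v}$. We set $|f|_\pm=|\langle v\rangle^{\pm1/2}f|$, and $\|\cdot\|_{j,\pm}$ is the corresponding $H^j_x$ norm.

The triple $(\rho,u,\theta)$, with $u\in\mathbb R^3$, is identified with
\[
\Big(\rho+u\cdot v+\theta\,\frac{|v|^2-3}{2}\Big)\sqrt M ,
\]
whose squared norm is $\rho^2+|u|^2+\frac32\theta^2$. The orthogonal projection of $L^2_v$ onto these functions is $\bP$. We put
\[
g^\perp=g-\bP g,\qquad \bar g=\int_{\mathbb T^2}\bP g\,dx .
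\]

A force with values in $\operatorname{span}\{e_i\}$ is \emph{admissible} if
\[
[\eta]:=\sup_{t\ge0}\|\eta\|_{L^2(t,t+1;\mathsf H)}\le2B_0+1 .
\]
The random force is almost surely admissible, and remains so after a change of $L^2$ norm at most $1$.

Condition \eqref{regime} is always assumed, with $\eps_0\le1$. In particular $\eps/\gamma\le\min\{\eps_0,\sqrt\eps\}$. Constants may depend on $\kappa$ and on the noise, but never on $\eps$ or $\gamma$.

\section{Framework and results}\label{sec:frame}

\subsection{A mixing criterion with a slow direction}
Let $(X,d)$ be a bounded Polish space. Let $(P_n)$ be the semigroup of a Markov chain on $X$ such that $\Lip(P_1f)\le L_0\Lip(f)$ for all Lipschitz functions $f$. We make two hypotheses.

\begin{itemize}
\item[$\mathbf{(G)}$] \textbf{Gradient bound.} There are $T\in\mathbb N$, $C_0>0$, $\alpha\in(0,1]$ and a function $h$ on $X\times X$ with $\alpha d\le h\le d$, such that for all Lipschitz $f$ and all $x,x'\in X$,
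\[
|P_Tf(x)-P_Tf(x')|\le\Lip(f)\Big(d(x,x')-\tfrac12h(x,x')\Big)+C_0\Osc(f)\,h(x,x').
\]
\item[$\mathbf{(I)}$] \textbf{Irreducibility.} There are $z\in X$, $j\in\mathbb N$ and $p>0$ such that, from every initial point, the chain is within distance $1/(16C_0)$ of $z$ at time $jT$ with probability at least $p$.
\end{itemize}

\begin{theorem}\label{thm:criterion}
Assume $\mathbf{(G)}$ and $\mathbf{(I)}$, and set $\|f\|_*=\max\{\Lip(f),4C_0\Osc(f)\}$. Then
\begin{equation}\label{gap}
\|P_nf\|_*\le Ce^{-c\alpha n}\|f\|_*,
\end{equation}
where $C,c>0$ depend only on $L_0,T,j,p$. The chain has a unique stationary measure.
\end{theorem}

\begin{proof}
The right-hand side in $\mathbf{(G)}$ is at most $\|f\|_*(d-h/4)$. Hence $\Lip(P_Tf)\le(1-\alpha/4)\|f\|_*$. As $P_T$ does not increase oscillations, it does not increase $\|\cdot\|_*$, and the same Lipschitz bound holds for $P_{jT}f$. By $\mathbf{(I)}$,
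\[
4C_0\Osc(P_{jT}f)\le4C_0\Big((1-p)\Osc(f)+\frac{p}{8C_0}\Lip(f)\Big)\le\Big(1-\frac p2\Big)\|f\|_* .
\]
Thus $\|P_{jT}f\|_*\le(1-\alpha p/4)\|f\|_*$, and \eqref{gap} follows by iteration. In particular, the laws of the chain form a Cauchy sequence for the Wasserstein-1 distance, and the limit does not depend on the initial law. It is the unique stationary measure.
\end{proof}

\subsection{Uniform estimates for the kinetic equation}
The first proposition is deterministic. It shows that solutions stay bounded and approach the incompressible subspace.

\begin{proposition}\label{prop:global}
There are $R_*,c>0$ with the following property. For every $R>0$ there are $\eps_0,C_R>0$ such that, for every admissible force and every $g_0\in\cH$ with $\|g_0\|_4\le R$, the solution is global and
\begin{gather}
\|g(t)\|_4\le C_R\quad(t\ge0),\qquad \|g(t)\|_4\le R_*\quad(t\ge C_R/\gamma),\label{gl1}\\
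|\bar g(t)|\le e^{-\gamma t}|\bar g_0|+C_R\,\eps/\gamma,\label{gl2}\\
\|g(t)-\Pi g(t)-\bar g(t)\|_0\le C_R\big(e^{-ct}\|g_0-\Pi g_0\|_0+\sqrt\eps\big),\label{gl3}\\
\|\Pi g(t)\|_0\le C_R\big(e^{-ct}+[\eta]+\sqrt\eps\big).\label{gl4}
\end{gather}
\end{proposition}

The second one compares solutions on bounded time intervals.

\begin{proposition}\label{prop:diff}
For all $K,T>0$ there are $\eps_0,C>0$ such that the following holds. Let $g,g'$ be solutions on $[0,\tau]$, $\tau\le T$, with admissible forces $\eta,\eta'$, and suppose that $\|g\|_4,\|g'\|_4\le K$ there. Set
\[
w=g'-g,\qquad\zeta=\eta'-\eta,\qquad\mathfrak d=\|w(0)\|_4+\|\zeta\|_{L^2(0,\tau;\mathsf H)} .
\]
Then, for $t\le\tau$,
\begin{equation}\label{lip}
\|w(t)\|_4\le C\mathfrak d,\qquad|\bar w(t)|\le e^{-\gamma t}|\bar w(0)|+C\eps\mathfrak d .
\end{equation}
If $\zeta=0$ and $\tau\ge1$, then
\begin{equation}\label{AC}
\|w(1)\|_4\le C\big(\|w(0)\|_0+\eps\|w(0)\|_4\big).
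\end{equation}
If $\su$ solves \eqref{NS} with the force $\eta$ and $\su(0)=\Pi g(0)$, then, for $t\le\tau$,
\begin{equation}\label{compare}
\|g(t)-\su(t)\|_0\le C\big(\|g(0)-\Pi g(0)\|_0+\eps/\gamma\big).
\end{equation}
\end{proposition}

For $K,\delta>0$, let $X(K,\delta)$ be the set of $g_0\in\cH$ whose solution, for every admissible force, is global and satisfies
\[
\|g(t)\|_4\le K,\qquad\|g(t)-\Pi g(t)\|_0+\gamma^{-1}|\bar g(t)|\le\delta\qquad\text{for all }t\ge0 .
\]
Let $X_{K,\delta}$ be the set defined in the same way, using only the forces with $\|\eta_n\|_E\le B_0+\frac12$ for all $n$. Such forces are admissible, so $X(K,\delta)\subset X_{K,\delta}$. They are also stable under concatenation, so $X_{K,\delta}$ is invariant at integer times under each of them. For $\eps_0$ small in terms of $K$, the set $X_{K,\delta}$ is closed, by \eqref{gl1} and \eqref{lip}.

The third proposition is the stabilization step.

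\begin{proposition}\label{prop:stab}
For every $K>0$ there are $T\in\mathbb N$ and $C_0,C_1,\delta_0,\eps_0>0$ such that the following holds. Let $\delta\le\delta_0$, and let $g_0,g_0'\in X_{K,\delta}$ satisfy $h:=\|g_0'-g_0\|_4\le\delta_0$. Then there is a random force $\eta'$, which is a measurable function of $\eta$ with $\|\eta_n'-\eta_n\|_E\le\frac12$ for all $n$, such that
\begin{equation}\label{TV}
\|\Law(\eta')-\Law(\eta)\|_{\rm TV}\le C_0h .
\end{equation}
Moreover, the solutions $g$ and $g'$ driven by $\eta$ and $\eta'$ have a difference $w$ satisfying
\begin{equation}\label{stab}
\mathbb E\|w(T)\|_4\le\tfrac14h+C_1|\bar w(0)|,\qquad|\bar w(T)|\le e^{-\gamma}|\bar w(0)|+C_0\eps h .
\end{equation}
\end{proposition}

\subsection{Proof of the Main Theorem}
Statement (a) is contained in \eqref{gl1}. We enlarge $R_*$ so that all stationary measures of \eqref{NS}, for $\gamma\in[0,1]$, are concentrated on $\{\|\su\|_4\le R_*\}$; see Appendix~\ref{app:NS}.

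Fix $R\ge R_*$. Let $R_1\ge R$ bound, in $\|\cdot\|_4$, the solutions of \eqref{NS} with $\|\su_0\|_4\le R$ and admissible forces. Take $K=C_{R_1}$ from \eqref{gl1} and the corresponding constants from Proposition~\ref{prop:stab}. We may assume $C_0\ge1/\delta_0$. We apply Theorem~\ref{thm:criterion} with
\[
X=X_{K,\delta},\qquad d(g,g')=\|g-g'\|_4+2C_1\gamma^{-1}|\bar g-\bar g'|,\qquad h(g,g')=\|g-g'\|_4,
\]
and $\alpha=\gamma/(1+2C_1)$. The number $\delta\le\delta_0$ is fixed below, and $\eps_0$ is chosen last. By Proposition~\ref{prop:global}, for small $\eps_0$ we have:
\begin{enumerate}
\item[(i)] $X$ contains every $g_0$ with $\|g_0\|_4\le R_1$ and $\|g_0-\Pi g_0\|_0\le R\eps$;
\item[(ii)] if $\|g_0\|_4\le R$, then $g_n\in X$ for all $n\ge n_0:=\lceil\gamma^{-1}(C+\log\gamma^{-1})\rceil$.
\end{enumerate}
By \eqref{lip}, the constant $L_0$ can be chosen independently of $\eps$ and $\gamma$.

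\subsubsection{Verification of the gradient bound}
If $h>\delta_0$, the inequality in $\mathbf{(G)}$ is trivial, since $C_0h\ge1$. Suppose $h\le\delta_0$. Using \eqref{stab} and $e^{-\gamma}\le1-\gamma/2$, we get
\[
\mathbb E\,d\big(g(T),g'(T)\big)\le\Big(\frac14+2C_0C_1\frac\eps\gamma\Big)h+2C_1\gamma^{-1}|\bar w(0)|\le d(g_0,g_0')-\frac h2,
\]
provided $8C_0C_1\eps_0\le1$. Both $g(T)$ and $g'(T)$ lie in $X$. By \eqref{TV},
\[
|\mathbb Ef(g'(T))-P_Tf(g_0')|\le C_0h\Osc(f).
\]
These two bounds give $\mathbf{(G)}$.

\subsubsection{Verification of irreducibility}
Fix $s>0$ and $n=jT$. By $\mathbf{(S2)}$, the event $\{\|\eta_i\|_E\le s\text{ for all }i<n\}$ has a probability $p>0$ that depends only on $s$ and $n$. On this event, \eqref{gl4} and the definition of $X$ give, for every $g_0\in X$,
\[
\|g_{n-1}\|_0\le C(e^{-cn}+s+\sqrt\eps)+\delta .
\]
On $[n-1,n]$ we compare $g$ with the unforced solution issued from $g_{n-1}$ by \eqref{lip}, and the latter with the zero solution by \eqref{AC}. This yields
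\[
d(g_n,0)\le C(e^{-cn}+s+\sqrt\eps+\delta),
\]
where $C$ depends only on $K$. Taking $j$ large and $s,\delta,\eps_0$ small, we obtain $\mathbf{(I)}$ with $z=0$.

\subsubsection{Mixing}
Theorem~\ref{thm:criterion} provides a stationary measure $\mu^{\eps,\gamma}$ on $X$. A function that is $1$-Lipschitz for $\|\cdot\|_4$ satisfies $\|f\|_*\le C$ on $X$. So \eqref{gap} and (ii) give
\[
\mathsf W_4(\Law(g_n),\mu^{\eps,\gamma})\le Ce^{-c\gamma(n-n_0)}\qquad\text{for }n\ge n_0 .
\]
For $n<n_0$ the same bound follows from (a). We may assume $c\le1$, and then \eqref{mixing} follows. Integrating \eqref{mixing} in $g_0$ proves uniqueness, and \eqref{gl1} gives the claim on the support. This proves (b).

\subsubsection{Hydrodynamic limit}
Let $f$ be $1$-Lipschitz for $\|\cdot\|_0$. We apply \eqref{lip} and \eqref{AC} to the first time step, and \eqref{gap} to the remaining ones. For $g,g'\in X$ this gives
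\begin{equation}\label{weaklip}
|P_nf(g)-P_nf(g')|\le Ce^{-c\gamma n}\big(\|g-g'\|_0+\gamma^{-1}|\bar g-\bar g'|+\eps/\gamma\big),
\end{equation}
which also holds trivially for $n=0$.

Let $S$ be the time-one map of the kinetic equation. By (i), the points $g_0$, $\su_i$ and $S(\su_i,\eta_i)$ lie in $X$. We have
\[
P_nf(\su_0)-\mathbb Ef(\su_n)=\sum_{i=0}^{n-1}\mathbb E\Big[P_{n-i-1}f\big(S(\su_i,\eta_i)\big)-P_{n-i-1}f(\su_{i+1})\Big].
\]
By \eqref{compare}, $\|S(\su_i,\eta_i)-\su_{i+1}\|_0\le C\eps/\gamma$. Comparison with the zero solution in \eqref{lip} gives $|\overline{S(\su_i,\eta_i)}|\le C\eps$, while $\bar\su_{i+1}=0$. Hence \eqref{weaklip} bounds the sum by
\[
C\frac{\eps}{\gamma}\sum_{i\ge0}e^{-c\gamma i}\le C\eps\gamma^{-2}.
\]
It also gives $|P_nf(g_0)-P_nf(\su_0)|\le C\eps/\gamma$. This proves \eqref{hydro}.

Let $\mu_\gamma$ be any stationary measure of $(\su_n)$, with $\gamma>0$. We integrate \eqref{hydro} over $g_0=\su_0$ with respect to $\mu_\gamma$ and let $n\to\infty$. This gives $\mathsf W_0(\mu^{\eps,\gamma},\mu_\gamma)\le C\eps\gamma^{-2}$. As $\eps$ is arbitrarily small, $\mu_\gamma$ is unique.

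Finally, the measures $\mu_\gamma$ are carried by a common compact subset of $\mathsf H$, and the time-one map of \eqref{NS} is continuous in $\gamma$. Every limit point as $\gamma\to0$ is therefore stationary for $\gamma=0$. Since $\mu_0$ is unique (Appendix~\ref{app:NS}), $\mu_\gamma\to\mu_0$. This completes the proof of the Main Theorem. \qed

\section{Proof of the uniform estimates}\label{sec:proofs}

We introduce the operators
\[
Lf=-\frac{2}{\kappa\sqrt M}Q(M,\sqrt Mf),\qquad\Gamma(f,f')=\frac{1}{\kappa\sqrt M}Q(\sqrt Mf,\sqrt Mf'),
\]
together with $\sa=\nabla_v+v/2$ and its adjoint $\sa^*=-\nabla_v+v/2$. Equation \eqref{boltzmann} becomes
\begin{equation}\label{geq}
\partial_tg+\mathcal Tg=\eps^{-1}\Gamma(g,g)+\eta\cdot v\sqrt M+\eps\,\sa^*\cdot(\eta g),\qquad\mathcal T=\eps^{-1}v\cdot\nabla+\eps^{-2}L+\gamma\,\sa^*\cdot\sa .
\end{equation}
The operator $\sa^*\cdot\sa$ commutes with $\bP$ and maps $(\rho,u,\theta)$ to $(0,u,2\theta)$. The properties of $L$ and $\Gamma$, and the local Cauchy theory for \eqref{geq}, are recalled in Appendix~\ref{app:collision}.

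\subsection{Energy estimates and asymptotic compactness}\label{sec:energy}
Let $\mathfrak m$ be the Fourier multiplier $\min\{|k|,1/\eps\}$, and set
\[
\cD_j(w)=\|w\|_j^2+\|\mathfrak mw\|_j^2+\eps^{-2}\|w^\perp\|_{j,+}^2+\gamma\|\sa w\|_j^2 .
\]

\begin{lemma}\label{lem:energy}
For $j\in\{0,4\}$ there is a quadratic form $\cE_j$ with $\frac12\|w\|_j^2\le\cE_j(w)\le2\|w\|_j^2$ and the following property. If
\[
\partial_tw+\mathcal Tw=\eps^{-1}G+\zeta\cdot v\sqrt M+\eps\,\sa^*\cdot H,\qquad\bP G=0,
\]
then
\begin{equation}\label{energy}
\frac{d}{dt}\cE_j(w)+c\,\cD_j(w)\le C\big(\cE_j(w)+\|G\|_{j,-}^2+\|\zeta\|_j^2+\|H\|_j^2\big).
\end{equation}
Moreover, for any $w$ and any $a>0$,
\begin{equation}\label{interp}
\|w\|_0+\eps^4\|w\|_4\le a\quad\Longrightarrow\quad\cD_4(w)\ge c\,a^{-1/2}\,\cE_4(w)^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
We work on one Fourier mode $f=\widehat w(k)$ and omit the hats on the sources. By \eqref{coercive} and $\eps^2\le\gamma$,
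\begin{equation}\label{basic}
\frac{d}{dt}|f|^2+c\,\eps^{-2}|f^\perp|_+^2+\gamma|\sa f|^2\le C\big(|f|^2+|G|_-^2+|\zeta|^2+|H|^2\big).
\end{equation}
This suffices for $k=0$.

For $k\ne0$ put $\omega=k/|k|$ and $\mathsf T=i\omega\cdot v$. Writing $\bP f=(\rho,u,\theta)$, we define a self-adjoint operator $\mathsf K$ by
\[
\langle\mathsf Kf,f\rangle=\re\big\langle(\mathsf T\bP f)^\perp,f\big\rangle+\tfrac12\re\big(i\rho\,\overline{\omega\cdot u}\big),
\]
where the bar denotes complex conjugation in this proof. It is bounded uniformly in $\omega$, and its range consists of polynomials of degree at most three times $\sqrt M$. If $f=\bP f$, then $(\mathsf Tf)^\perp=i(u\cdot A\omega+\theta B\cdot\omega)$, with $A,B$ as in \eqref{AB}. Hence
\begin{align*}
2\re\langle\mathsf Kf,\mathsf Tf\rangle&=|(\mathsf Tf)^\perp|^2+\tfrac12\big(|\rho|^2+\re\rho\overline\theta-|\omega\cdot u|^2\big)\\
&\ge\tfrac12|u|^2+\tfrac52|\theta|^2+\tfrac12\big(|\rho|^2+\re\rho\overline\theta\big)\ge c|f|^2 .
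\end{align*}
The form on the left is bounded on $L^2_v$. It is therefore at least $c|f|^2-C|f^\perp|^2$ for general $f$.

Let $\sigma=\eps\mathfrak m^2/|k|$, so that $\sigma\le\eps\mathfrak m\le1$. The equation gives
\begin{align*}
\sigma\frac{d}{dt}\langle\mathsf Kf,f\rangle\le{}&-c\,\mathfrak m^2|f|^2+C\mathfrak m^2|f^\perp|^2+C\mathfrak m|f|\big(\eps^{-1}|f^\perp|+|G|_-\big)\\
&+C|f|\big(|f|+|\zeta|+|H|\big).
\end{align*}
We add a small fixed multiple $\beta_0$ of this inequality to \eqref{basic}, and sum over $k$ with the weights $\langle k\rangle^{2j}$. This proves \eqref{energy} for
\[
\cE_j=\sum_k\langle k\rangle^{2j}\big(|f|^2+\beta_0\sigma\langle\mathsf Kf,f\rangle\big).
\]

To prove \eqref{interp}, define $N$ by $N^4=\|w\|_4/(8a)$. Then $N\le1/\eps$. If $N\ge1$, splitting the frequencies at $|k|=N$ gives
\[
\|w\|_4^2\le16N^8a^2+N^{-2}\|\mathfrak mw\|_4^2=\tfrac14\|w\|_4^2+N^{-2}\|\mathfrak mw\|_4^2 .
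\]
Thus $\cD_4\ge\frac34N^2\|w\|_4^2$. The same inequality is obvious if $N<1$.
\end{proof}

We next record bilinear estimates. Apply \eqref{bilinear} to the Fourier coefficients and use $H^4\cdot H^j\subset H^j$. For $j\in\{0,4\}$ this gives
\begin{equation}\label{product}
\begin{gathered}
\|\Gamma(f,w)-\Gamma(\bP f,\bP w)\|_{j,-}\le C\big(\|f\|_4\|w^\perp\|_{j,+}+\|f^\perp\|_{4,+}\|w\|_j\big),\\
\|\Gamma(\bP f,\bP w)\|_{j,-}\le C\|f\|_4\|w\|_j .
\end{gathered}
\end{equation}

\begin{proof}[Proof of \eqref{lip} and \eqref{AC}]
The difference $w$ solves the equation of Lemma~\ref{lem:energy} with
\[
G=\Gamma(g+g',w),\qquad H=\zeta g'+\eta w .
\]
By \eqref{product},
\begin{equation}\label{Gbound}
\|G\|_{j,-}^2\le C\big(1+\|(g+g')^\perp\|_{4,+}^2\big)\|w\|_j^2+C\|w^\perp\|_{j,+}^2 .
\end{equation}
For small $\eps$, the last term is absorbed by $\cD_j(w)$.

First compare $g$ with the zero solution. Then $\|g^\perp\|_{4,+}^2\|g\|_4^2\le K^2\eps^2\cD_4(g)$ is absorbed as well, and \eqref{energy} gives $\int_0^\tau\cD_4(g)\le C$. The same holds for $g'$. Hence
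\begin{equation}\label{gperp}
\int_0^\tau\|(g+g')^\perp\|_{4,+}^2\,dt\le C\eps^2 .
\end{equation}
For the pair $(g,g')$ we now obtain
\begin{equation}\label{wenergy}
\frac{d}{dt}\cE_j(w)+c\,\cD_j(w)\le\beta(t)\cE_j(w)+C\|\zeta\|_0^2,\qquad\beta\ge0,\quad\int_0^\tau\beta\le C .
\end{equation}
Gronwall's lemma yields
\begin{equation}\label{wdiss}
\sup_{t\le\tau}\|w(t)\|_4^2+\int_0^\tau\cD_4(w)\,dt\le C\mathfrak d^2 .
\end{equation}
The mean satisfies
\[
\partial_t\bar w+\gamma\,\sa^*\cdot\sa\,\bar w=\eps\int_{\mathbb T^2}\bP(\sa^*\cdot H)\,dx,
\]
and its density component vanishes. This proves \eqref{lip}.

Now let $\zeta=0$. By \eqref{wenergy} with $j=0$ and $j=4$, the hypothesis of \eqref{interp} holds on $[0,1]$ with $a=C(\|w(0)\|_0+\eps^4\|w(0)\|_4)$. So $y=e^{-\int_0^t\beta}\cE_4(w)$ satisfies $y'\le-ca^{-1/2}y^{5/4}$. This implies $y(1)\le Ca^2$, and \eqref{AC} follows.
\end{proof}

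We shall also need a bound on the microscopic part at each time. In the same setting,
\begin{equation}\label{micro}
\|w^\perp(t)\|_0\le e^{-ct/\eps^2}\|w^\perp(0)\|_0+C\mathfrak d\,\eps/\gamma .
\end{equation}
To see this, test the equation against $w^\perp$. The term $\zeta\cdot v\sqrt M$ drops out, and the transport term reduces to $\eps^{-1}(v\cdot\nabla\bP w,w^\perp)$. By \eqref{Gbound} and \eqref{wdiss},
\[
\frac{d}{dt}\|w^\perp\|_0^2+\frac{2c}{\eps^2}\|w^\perp\|_0^2\le C\mathfrak d^2+C\mathfrak d^2\|(g+g')^\perp\|_{4,+}^2+\frac{\eps^2}{\gamma}\|H\|_0^2 .
\]
By \eqref{gperp}, the last two terms have integral at most $C\mathfrak d^2\eps^2/\gamma$. This gives \eqref{micro}.

\subsection{The fluid system and acoustic cancellations}
For $V=(\rho,u,\theta)$ define
\begin{align*}
\cA V&=\big(\dvg u,\ \nabla(\rho+\theta),\ \tfrac23\dvg u\big),\\
\cQ(V,V)&=\big(0,\ \dvg(u\otimes u-\tfrac13|u|^2I),\ \tfrac53\dvg(u\theta)\big),\\
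\cL V&=\big(0,\ -\nu\Delta u-\tfrac\nu3\nabla\dvg u+\gamma u,\ -\lambda\Delta\theta+2\gamma\theta\big).
\end{align*}
Here $\nu,\lambda>0$ are given by \eqref{isotropy}, and $\cQ$ is extended to a symmetric bilinear map. The operator $\cA$ is skew-adjoint, $\cL$ is symmetric, and
\begin{equation}\label{fluidbounds}
(\cL V,V)\ge c\big(\|\nabla u\|_0^2+\|\nabla\theta\|_0^2\big),\qquad\|\cQ(V,V')\|_{-1}\le C\|V\|_0\|V'\|_2 .
\end{equation}
With $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$, we set
\[
\cJ f=\big(0,\ \dvg\langle\hat A,f\rangle,\ \tfrac23\dvg\langle\hat B,f\rangle\big),\qquad U=\bP g-\eps\cJ g .
\]
Note that $\cJ f=\cJ f^\perp$ and $\|\cJ f\|_3\le C\|f\|_4$. Also $\bar U=\bar g$.

\begin{lemma}\label{lem:fluid}
In the setting of Proposition~{\rm\ref{prop:diff}},
\begin{equation}\label{fluid}
\partial_tU+\eps^{-1}\cA U+\cQ(U,U)+\cL U=\eta+r .
\end{equation}
If $r'$ is the remainder associated with $g'$, then
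\[
\|r\|_{L^2(0,\tau;H^1)}\le C\eps,\qquad\|r'-r\|_{L^2(0,\tau;H^1)}\le C\eps\mathfrak d .
\]
\end{lemma}

\begin{proof}
The definitions give $\bP(v\cdot\nabla g)=\cA\bP g+\cJ Lg$. For $V=\bP V$, \eqref{isotropy} and \eqref{quadratic} give
\[
\cJ\Gamma(V,V)=\cQ(V,V),\qquad-\cJ(v\cdot\nabla V)+\gamma\,\sa^*\cdot\sa V=\cL V .
\]
Applying $\bP-\eps\cJ$ to \eqref{geq}, we obtain \eqref{fluid} with
\begin{align*}
r={}&-\cA\cJ g^\perp+\cJ(v\cdot\nabla g^\perp)-\cJ\big[\Gamma(g,g)-\Gamma(\bP g,\bP g)\big]\\
&-\eps\,\cQ(U+\bP g,\cJ g)-\eps\,\cL\cJ g+\eps\,\bP\sa^*\cdot(\eta g)+\eps\,\cJ\sa^*\cdot(\gamma\,\sa g-\eps\eta g).
\end{align*}
Each term involves at most three derivatives in $x$. Weights and derivatives in $v$ can be moved onto $\hat A$ and $\hat B$, by \eqref{hatreg}.

In view of \eqref{product}, the first line contributes to $\|r'-r\|_1$ at most
\[
C\big(\|w^\perp\|_{4,+}+\|(g+g')^\perp\|_{4,+}\|w\|_4\big).
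\]
The second line contributes at most
\[
C\eps\big((1+\|\eta\|_0)\|w\|_4+\|\zeta\|_0+\gamma\|\sa w\|_4\big).
\]
By \eqref{gperp} and \eqref{wdiss}, both are $O(\eps\mathfrak d)$ in $L^2(0,\tau)$. The bound on $r$ follows by comparison with the zero solution.
\end{proof}

\begin{proof}[Proof of \eqref{compare}]
Write $\cQ(\su,\su)=\Pi\cQ(\su,\su)-(0,\nabla\pi,0)$, where $\pi$ has zero mean. Since $\su$ is bounded in $H^4$, so is $\pi$, and $\partial_t\pi$ is bounded in $L^2_{t,x}$. The triple $U_*=(\eps\pi,\su,0)$ solves \eqref{fluid} with the remainder $(\eps\partial_t\pi,0,0)$.

Let $V=U-U_*$. Since $\cQ$ is in divergence form and has no density component,
\[
|(\cQ(U+U_*,V),V)|\le C\|V\|_0(\cL V,V)^{1/2}.
\]
The energy estimate and Gronwall's lemma give $\|V(t)\|_0\le C(\|V(0)\|_0+\eps)$. Together with \eqref{micro}, this proves \eqref{compare} and completes the proof of Proposition~\ref{prop:diff}.
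\end{proof}

We now turn to the cancellations. For $V=\bP V$, put
\[
V^\sharp=V-\Pi V-\bar V .
\]
The three components $\Pi V$, $\bar V$, $V^\sharp$ are orthogonal, and $\cL$ preserves this decomposition. The operator $\cA$ vanishes on the first two components and takes values in the third. On a time interval $I$, let
\[
\mathcal N(V)=\sup_I\|V\|_1+\int_I\|\partial_tV+\eps^{-1}\cA V\|_1\,dt .
\]
In the setting of Lemma~\ref{lem:fluid}, $\mathcal N(U)\le C$ and $\mathcal N(U'-U)\le C\mathfrak d$.

\begin{lemma}\label{lem:average}
For any time-dependent triples $U,W$ whose densities have zero mean,
\begin{gather}
\Big|\int_I(\cQ(U,U),\Pi U)\,dt\Big|+\Big|\int_I(\cQ(U,U),U^\sharp)\,dt\Big|\le C\eps\,\mathcal N(U)^3,\label{av1}\\
\Big|\int_I(\cQ(\Pi U,W),W^\sharp)\,dt\Big|\le C\eps\,\mathcal N(U)\,\mathcal N(W)^2,\label{av2}\\
\int_I\|W^\sharp\|_1^2\,dt\le C\int_I(\cL W^\sharp,W^\sharp)\,dt+C\eps\,\mathcal N(W)^2 .\label{av3}
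\end{gather}
\end{lemma}

\begin{proof}
Let $\Phi$ be a bounded multilinear form on $H^1$, evaluated on copies of $U$ and $W$. Let $\partial_{\cA}\Phi$ be its derivative in the direction $(\cA U,\cA W)$. Then $\partial_{\cA}\Phi+\eps\frac{d}{dt}\Phi$ is $\eps$ times the derivative of $\Phi$ in the direction $(\partial_t+\eps^{-1}\cA)(U,W)$. Consequently $|\int_I\partial_{\cA}\Phi\,dt|$ is at most $C\eps$ times the product of the norms $\mathcal N$ of the arguments. We call expressions of the form $\partial_{\cA}\Phi$ \emph{oscillatory}.

For a triple $(\rho,u,\theta)$, write the planar part of $u$ as $b+q$, where $b$ is divergence-free and $q$ is a gradient. Put $p=\rho+\theta$. Then
\[
\partial_{\cA}b=0,\qquad\partial_{\cA}q=\nabla p,\qquad\partial_{\cA}p=\tfrac53\dvg q,\qquad\partial_{\cA}(\nabla\Delta^{-1}\rho)=q .
\]
Let $\su=\Pi U$. Two kinds of terms are oscillatory.
\begin{enumerate}
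\item[(1)] A trilinear term in $\su$, $b$ and $q$ with one derivative. To obtain $\Phi$, replace $q$ by $\nabla\Delta^{-1}\rho$.
\item[(2)] The term $\int\su\cdot q\,\dvg q$. It equals $\frac35\partial_{\cA}\int p\,\su\cdot q$, because $\int p\,\su\cdot\nabla p=0$.
\end{enumerate}

\vspace{1mm}
\noindent\emph{Step 1: Proof of \eqref{av1}.} In terms of the components of $U$,
\[
(\cQ(U,U),\Pi U)=-\int\nabla\su:(b+q)\otimes(b+q).
\]
The term with $b\otimes b$ vanishes, because $b-\su$ is constant in $x$. The mixed terms are of the first kind. The term with $q\otimes q$ is of the second kind, because $q\cdot\nabla q$ is a gradient.

Next, integration by parts gives
\[
(\cQ(U,U),U)=\int\Big(\frac56|u|^2+\frac54\theta^2\Big)\dvg u=\partial_{\cA}\int\Big(\frac16\rho^3+\frac12p|u|^2+\frac34\rho\theta^2+\frac12\theta^3\Big).
\]
Since $\cQ$ has zero mean, $(\cQ(U,U),U^\sharp)$ is the difference of these two oscillatory expressions.

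\vspace{1mm}
\noindent\emph{Step 2: Proof of \eqref{av2}.} We now use the components of $W$. The temperature and the third velocity component of $2\cQ(\su,W)$ are $\frac53\su\cdot\nabla\theta$ and $\su\cdot\nabla u_3$, and they contribute zero. Hence
\[
2(\cQ(\su,W),W^\sharp)=-\int\nabla q:\Big(\su\otimes(b+q)+(b+q)\otimes\su-\tfrac23\,\su\cdot(b+q)\,I\Big).
\]
The terms containing $b$ are of the first kind. As $\nabla q$ is symmetric, the others add up to
\[
-\int\su\cdot\nabla|q|^2+\frac23\int\su\cdot q\,\dvg q .
\]
The first integral vanishes, and the second is of the second kind.

\vspace{1mm}
\noindent\emph{Step 3: Proof of \eqref{av3}.} We have
\[
\partial_{\cA}\int q\cdot\nabla\rho=\|\nabla\rho\|_0^2+\int\nabla\theta\cdot\nabla\rho-\|\dvg q\|_0^2 .
\]
This controls the time integral of $\|\nabla\rho\|_0^2$. The other components are controlled by \eqref{fluidbounds}, and Poincar\'e's inequality concludes the proof.
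\end{proof}

These estimates will be combined with an integral form of Gronwall's lemma. Let $y$ be continuous and let $b\ge0$ be a constant. Then
\begin{equation}\label{gronwall}
y(t_2)-y(t_1)+c\int_{t_1}^{t_2}y\le b\quad(0\le t_2-t_1\le1)\qquad\Longrightarrow\qquad y(t)\le e^{-ct}y(0)+Cb .
\end{equation}
Indeed, set $\psi(t)=y(t)-y(0)+c\int_0^ty$. For $t\le1$,
\[
y(t)-e^{-ct}y(0)=e^{-ct}\psi(t)+c\int_0^te^{-c(t-s)}\big(\psi(t)-\psi(s)\big)\,ds\le b,
\]
and it remains to iterate over unit intervals.

\subsection{Proof of Proposition~\ref{prop:global}}
Let $K>R$ be a number to be chosen in terms of $R$. We work on the maximal time interval on which the solution exists and $\|g\|_4\le K$. In this proof, constants written $c$ and $C$ do not depend on $K$ or $R$.

\vspace{2mm}
\noindent\emph{Step 1: Low norms.}
We test \eqref{fluid} against $\Pi U$ and against $U^\sharp$. By Lemmas~\ref{lem:fluid} and~\ref{lem:average}, for $0\le t_2-t_1\le1$,
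\begin{equation}\label{low}
\begin{aligned}
\Big[\|\Pi U\|_0^2\Big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}\|\Pi U\|_1^2&\le C[\eta]^2+C_K\eps,\\
\Big[\|U^\sharp\|_0^2\Big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}\|U^\sharp\|_1^2&\le C_K\eps .
\end{aligned}
\end{equation}
We apply \eqref{gronwall} to these inequalities. We also iterate \eqref{lip} and \eqref{micro} over unit intervals, comparing $g$ with the zero solution. The result is
\begin{equation}\label{low2}
\begin{aligned}
\|\Pi U(t)\|_0^2&\le e^{-ct}\|\Pi U(0)\|_0^2+C[\eta]^2+C_K\eps,&\quad|\bar g(t)|&\le e^{-\gamma t}|\bar g_0|+C_K\eps/\gamma,\\
\|U^\sharp(t)\|_0^2&\le e^{-ct}\|U^\sharp(0)\|_0^2+C_K\eps,&\quad\|g^\perp(t)\|_0&\le e^{-ct}\|g_0^\perp\|_0+C_K\eps/\gamma .
\end{aligned}
\end{equation}

Recall that $\|U-\bP g\|_3\le CK\eps$, and that $\int\|g^\perp\|_1^2\le C_K\eps^2$ on unit intervals. If $\eps_0$ is small in terms of $K$, then \eqref{low} and \eqref{low2} give, for $t_0\le t\le t_0+1$,
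\begin{equation}\label{Theta}
1+\big(\|g(t)\|_0+\eps^4\|g(t)\|_4\big)^2+\int_{t_0}^{t}\|g\|_1^2\le\Theta(t_0):=C\big(1+R^2e^{-c\gamma t_0}\big).
\end{equation}

\vspace{2mm}
\noindent\emph{Step 2: High norms.}
By Moser's product estimate and the Brezis--Gallou\"et inequality \cite{BG80},
\[
\|\Gamma(\bP g,\bP g)\|_{4,-}^2\le C\|\bP g\|_{L^\infty_xL^2_v}^2\|g\|_4^2\le C\big(1+\|g\|_1^2\big)\,\cE_4\log(e+\cE_4),
\]
where $\cE_4=\cE_4(g)$. By \eqref{product}, the rest of $\Gamma(g,g)$ has squared norm at most $CK^2\eps^2\cD_4(g)$, and it is absorbed in \eqref{energy}. Using \eqref{interp} and \eqref{Theta}, we get on $[t_0,t_0+1]$
\[
\frac{d}{dt}\cE_4+c\,\Theta(t_0)^{-1/4}\cE_4^{5/4}\le C\big(1+\|\eta\|_0^2+\|g\|_1^2\big)(e+\cE_4)\log(e+\cE_4).
\]
Let $z=\log\log(e+\cE_4)$. Since
\[
\frac{\cE_4^{5/4}}{(e+\cE_4)\log(e+\cE_4)}\ge z^2-C,
\]
we have $z'+c\,\Theta(t_0)^{-1/4}z^2\le\beta$, where $\beta\ge0$ and $\int_{t_0}^{t}\beta\le C\Theta(t_0)$.

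The function $\tilde z=z-\int_{t_0}^t\beta$ is non-increasing. As long as it is positive, it satisfies $\tilde z'\le-c\,\Theta(t_0)^{-1/4}\tilde z^2$. Therefore
\[
z(t)\le C\Theta(t_0)+\min\Big\{z(t_0),\ \frac{C\,\Theta(t_0)^{1/4}}{t-t_0}\Big\},\qquad t_0<t\le t_0+1 .
\]

Take $t_0=0$ for $t\le1$, and $t_0=t-1$ for $t\ge1$. This gives $\|g(t)\|_4\le K_0(R)$, where $K_0(R)\ge R$ does not depend on $K$. With the choice $K=2K_0(R)$, the maximal interval must be $[0,\infty)$. For $t\ge C_R/\gamma$, the quantity $\Theta(t-1)$ is bounded independently of $R$. This proves \eqref{gl1}. Finally, \eqref{gl2}--\eqref{gl4} follow from \eqref{low2}. \qed

\subsection{Proof of Proposition~\ref{prop:stab}}
We take $T=n+2$ and divide $[0,T]$ into three stages. On $[0,n]$ we wait for the acoustic and thermal part of $w$ to decay. On $[n,n+1]$ we control the incompressible part. On $[n+1,n+2]$ we recover the high norm.

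The integer $n$ and a second integer $m$ are chosen at the end. Constants $C$ depend only on $K$. Constants $C_n$ may also depend on $n$, and those in $O(\cdot)$ on both $n$ and $m$. We put
\[
\vartheta=(\delta+h+\eps/\gamma)^{1/2},
\]
and we may assume $\vartheta\le1$.

\vspace{2mm}
\noindent\emph{Step 1: The shift of the noise.}
Let $\su$ solve \eqref{NS} with the force $\eta$ and $\su(0)=\Pi g_0$. It stays in a ball of $H^4$ whose radius depends only on $K$. With the feedback $\Xi_m$ of Lemma~\ref{lem:control}, we set
\[
\eta_n'=\eta_n+\zeta,\qquad\zeta=\Xi_m(\su(n),\eta_n)\,\Pi w(n),\qquad\eta_i'=\eta_i\quad(i\ne n).
\]
Here $\su(n)$ and $w(n)$ depend only on $\eta_0,\dots,\eta_{n-1}$, and $\|w(n)\|_4\le C_nh$ by \eqref{lip}. Thus $\zeta$ and its derivative in $\eta_n$ are $O(h)$. For small $\delta_0$, both have norm at most $\frac12$. In particular $\mathfrak d=O(h)$, and the second bound in \eqref{stab} follows from \eqref{lip}.

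To prove \eqref{TV}, condition on all the noise except the first $m$ coordinates $y$ of $\eta_n$. The vector $y$ has a Lipschitz density $\varrho$, supported in a box $Y\subset\mathbb R^m$. The map $\Psi(y)=y+\zeta(y)$ is injective on $Y$ and is $O(h)$-close to the identity in $C^1$. By the change of variables formula, for every Borel set $O\subset\mathbb R^m$,
\[
\mathbb P(\Psi(y)\in O)-\mathbb P(y\in O)\le\int_Y\big|\varrho(y)-\varrho(\Psi(y))\det D\Psi(y)\big|\,dy=O(h).
\]
This proves \eqref{TV}.

\vspace{2mm}
\noindent\emph{Step 2: The acoustic and thermal part.}
Let $W=U'-U$. By Lemma~\ref{lem:fluid},
\begin{equation}\label{Weq}
\partial_tW+\eps^{-1}\cA W+\cQ(U+U',W)+\cL W=\eta'-\eta+r'-r .
\end{equation}
We have $\|W\|_3+\mathcal N(W)=O(h)$. By \eqref{compare} and the definition of $X_{K,\delta}$, each of $U$, $U'$ and $\Pi U$ is within $O(\vartheta^2)$ of $\su$ in $\|\cdot\|_0$.

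Test \eqref{Weq} against $W^\sharp$. The force drops out. By \eqref{fluidbounds}, replacing $U+U'$ with $2\Pi U$ costs $O(\vartheta^2h^2)$. Hence \eqref{av2} and \eqref{av3} give
\[
\Big[\|W^\sharp\|_0^2\Big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}\|W^\sharp\|_0^2\le O(\vartheta^2h^2),\qquad0\le t_1\le t_2\le T .
\]
By \eqref{gronwall}, and by \eqref{lip} for the mean,
\begin{equation}\label{rest}
\sup_{[n,n+1]}\|W-\Pi W\|_0\le C\big(e^{-cn}h+|\bar w(0)|\big)+O(\vartheta h).
\end{equation}

\vspace{2mm}
\noindent\emph{Step 3: The incompressible part.}
Apply $\Pi$ to \eqref{Weq}. On $[n,n+1]$, the field $\Pi W$ solves the linearization of \eqref{NS} along $\su$, with the control $\zeta$ and the additional source
\[
\Pi\big[r'-r-2\cQ(\su,W-\Pi W)-\cQ(U+U'-2\su,W)\big].
\]
By \eqref{fluidbounds} and \eqref{rest}, the norm of this source in $L^2(n,n+1;H^{-1})$ obeys a bound of the form \eqref{rest}. Also, $\Pi W(n)=\Pi w(n)+O(\eps h)$.

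We use the energy estimate for the linearized system on a unit interval, whose constant depends only on $K$. Together with \eqref{rest} and \eqref{micro}, it gives
\[
\|w(n+1)\|_0\le\big\|(D_\su\mathsf S+D_\eta\mathsf S\,\Xi_m)(\su(n),\eta_n)\,\Pi w(n)\big\|_0+C\big(e^{-cn}h+|\bar w(0)|\big)+O(\vartheta h),
\]
where $\mathsf S$ is the time-one map of \eqref{NS}. Since $\eta_n$ is independent of $\su(n)$ and $w(n)$, Lemma~\ref{lem:control} bounds the expectation of the first term by $C_n\alpha_mh$, where $\alpha_m\to0$.

\vspace{2mm}
\noindent\emph{Step 4: Conclusion.}
The forces agree on $[n+1,n+2]$. By \eqref{AC},
\[
\mathbb E\|w(T)\|_4\le C_1|\bar w(0)|+\big(Ce^{-cn}+C_n\alpha_m+O(\vartheta)\big)h .
\]
We choose first $n$, then $m$, and finally $\delta_0$ and $\eps_0$, so that the bracket is at most $\frac14$. \qed

\appendix
\section{Auxiliary results}

\subsection{The collision operator}\label{app:collision}
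The following facts on hard spheres are classical; see \cite{CIP94,BGL91,Guo06}.

The operator $L$ is self-adjoint on $L^2_v$, its kernel is the range of $\bP$, and $\bP\Gamma=0$. Moreover,
\begin{gather}
\langle Lf,f\rangle\ge c|f^\perp|_+^2,\label{coercive}\\
|\Gamma(f,f')|_-\le C\big(|f|\,|f'|_++|f|_+|f'|\big).\label{bilinear}
\end{gather}
The functions
\begin{equation}\label{AB}
A=\Big(v\otimes v-\frac{|v|^2}{3}I\Big)\sqrt M,\qquad B=\frac{|v|^2-5}{2}\,v\sqrt M
\end{equation}
are orthogonal to $\ker L$. Their preimages $\hat A,\hat B\in(\ker L)^\perp$ satisfy
\begin{equation}\label{isotropy}
\langle\hat A_{ij},A_{kl}\rangle=\nu\Big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac23\delta_{ij}\delta_{kl}\Big),\quad\langle\hat B_i,B_j\rangle=\frac32\lambda\delta_{ij},\quad\langle\hat A_{ij},B_k\rangle=0,
\end{equation}
where $\nu$ and $\lambda$ are positive multiples of $\kappa$. For $V=(\rho,u,\theta)$ one has $\Gamma(V,V)=\frac12L(V^2/\sqrt M)$. Computing Gaussian moments, we obtain
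\begin{equation}\label{quadratic}
\langle\hat A,\Gamma(V,V)\rangle=u\otimes u-\tfrac13|u|^2I,\qquad\langle\hat B,\Gamma(V,V)\rangle=\tfrac52u\theta .
\end{equation}

We also use that every component $\hat\phi$ of $\hat A$ or $\hat B$ satisfies
\begin{equation}\label{hatreg}
\langle v\rangle\hat\phi\in L^2_v,\qquad\nabla_v\hat\phi\in L^2_v .
\end{equation}
To check this, write $L=\nu_0(v)-L_1$. Here $\nu_0$ is Lipschitz and comparable to $\langle v\rangle$, and $L_1$ is the bounded operator with Grad's kernel
\[
\frac{c_1}{|v-v_*|}\exp\Big(-\frac{|v-v_*|^2}{8}-\frac{(|v|^2-|v_*|^2)^2}{8|v-v_*|^2}\Big)-c_2|v-v_*|\,e^{-(|v|^2+|v_*|^2)/4}.
\]
The $v$-gradient of this kernel is at most $C\langle v\rangle(1+|v-v_*|^{-2})e^{-|v-v_*|^2/16}$. So $\langle v\rangle^{-1}\nabla_vL_1$ is bounded on $L^2_v$, by Young's inequality. Now \eqref{hatreg} follows from $\hat\phi=\nu_0^{-1}(\phi+L_1\hat\phi)$.

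\vspace{2mm}
By a solution of \eqref{geq} on $[0,\tau]$ we mean a function $g\in C([0,\tau];\cH)$ with $\sa g\in L^2(0,\tau;H^4_xL^2_v)$ that satisfies the equation. We have $|\langle v\rangle f|\le C(|f|+|\sa f|)$. Hence each Fourier mode of the linear equation in Lemma~\ref{lem:energy} is a variational parabolic problem, which is uniquely solvable and obeys the energy identity.

The same inequality gives $|f|_+^2\le C|f|(|f|+|\sa f|)$. By \eqref{bilinear}, for $\tau\le1$ the map $\Gamma$ sends the solution space into $L^2(0,\tau;\|\cdot\|_{4,-})$ with norm $O(\tau^{1/4})$. For fixed $\eps$ and $\gamma$, Lemma~\ref{lem:energy} and the contraction principle then give a unique local solution for every $g_0\in\cH$. It can be continued as long as $\|g\|_4$ stays bounded.

\subsection{The Navier--Stokes system}\label{app:NS}
We use the following standard properties of \eqref{NS}; see \cite[Chapter~2]{KS12}. They hold uniformly for $\gamma\in[0,1]$ and admissible forces.
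\begin{itemize}
\item Solutions issued from a bounded subset of $H^4$ stay in a bounded subset of $H^4$, and one ball of $H^4$ absorbs every bounded subset of $\mathsf H$. So stationary measures exist and are carried by this ball.
\item The time-one map $\mathsf S:\mathsf H\times E\to\mathsf H$ is smooth. The map and its derivatives are bounded on bounded sets and depend continuously on $\gamma$. The operator $D_\su\mathsf S$ is compact.
\end{itemize}

The next lemma adapts the argument of \cite{KNS20}. We include the proof because we need uniformity in $\gamma$. Let $E_m=\operatorname{span}\{\varphi_1,\dots,\varphi_m\}$, let $\mathsf M_m$ be the restriction of $D_\eta\mathsf S(\su_0,\eta)$ to $E_m$, and define
\[
\Xi_m(\su_0,\eta)=-\mathsf M_m^*\big(\mathsf M_m\mathsf M_m^*+m^{-1}\big)^{-1}D_\su\mathsf S(\su_0,\eta):\ \mathsf H\to E_m .
\]
For fixed $m$, this operator and its derivative in $\eta$ are bounded on bounded sets.

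\begin{lemma}\label{lem:control}
If $\su_0\in\mathsf H\cap H^4$ and $\eta\in E$ is observable, then $D_\eta\mathsf S(\su_0,\eta)$ has dense range in $\mathsf H$. Consequently, for every $K'>0$,
\[
\alpha_m:=\sup_{\|\su_0\|_4\le K',\ \gamma\in[0,1]}\mathbb E\big\|(D_\su\mathsf S+D_\eta\mathsf S\,\Xi_m)(\su_0,\eta_0)\big\|_{\mathsf H\to\mathsf H}\longrightarrow0\qquad\text{as }m\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\mathsf B(a,b)=\Pi(a\cdot\nabla b+b\cdot\nabla a)$. Suppose that $\phi$ is orthogonal to the range. Let $\psi\in C([0,1];\mathsf H)$ solve the adjoint equation with $\psi(1)=\phi$, so that
\[
\frac{d}{dt}(\psi,e)=\big(\psi,(\gamma-\nu\Delta)e+\mathsf B(\su,e)\big)\qquad\text{for }e\in\mathsf H\cap H^2 .
\]
By duality, $\psi(t)\perp e_i$ for all $t$ and $i$.

Let $e$ be a trigonometric polynomial orthogonal to $\psi(t)$ for all $t$. Then the right-hand side above vanishes identically. We differentiate it once more, using $\su\in C([0,1];H^3)$ and $\partial_t\su-\eta\in C([0,1];H^1)$. This shows that
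\[
\sum_i\eta^i(t)\,\big(\psi(t),\mathsf B(e_i,e)\big)
\]
agrees a.e.\ with a continuous function. The coefficients are of class $C^1$. Observability therefore gives $\mathsf B(e_i,e)\perp\psi(t)$ for all $t$ and $i$.

For the complex modes $\mathbf e_k=k^\perp e^{ik\cdot x}$, the field $\mathsf B(\mathbf e_k,\mathbf e_l)$ is a nonzero multiple of $\mathbf e_{k+l}$ whenever $k$ and $l$ are not parallel and $|k|\ne|l|$. By \cite[Section~4]{HM06}, under $\mathbf{(S1)}$ every nonzero frequency is reached from $\mathcal Z$ by such additions with $l\in\mathcal Z$. Hence $\psi=0$, and so $\phi=0$. The range is dense.

Now put $J=D_\su\mathsf S$ and $\mathsf R_m=(1+m\mathsf M_m\mathsf M_m^*)^{-1}$. Then
\[
J+\mathsf M_m\Xi_m=\mathsf R_mJ,\qquad0\le\mathsf R_{m+1}\le\mathsf R_m\le1 .
\]
If $\phi=\mathsf M_{m_0}\zeta$, then $(\mathsf R_m\phi,\phi)\le\|\zeta\|_E^2/m$ for $m\ge m_0$. Such vectors are almost surely dense, so $\mathsf R_m\to0$ strongly. As $J$ is compact, $\|J^*\mathsf R_mJ\|$ decreases to zero almost surely.

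The expectation $\mathbb E\|J^*\mathsf R_mJ\|$ is continuous in $(\su_0,\gamma)$ on the compact subset $\{\|\su_0\|_4\le K'\}\times[0,1]$ of $\mathsf H\times\mathbb R$. By Dini's theorem it tends to zero uniformly. It remains to note that $\|\mathsf R_mJ\|^2\le\|J^*\mathsf R_mJ\|$.
\end{proof}

Finally, the uniqueness of $\mu_0$ follows from \cite[Theorem~1.1]{KNS20}. That theorem gives a unique stationary measure on a compact invariant set under four conditions:
\begin{enumerate}
\item the time-one map is smoothing, of class $C^2$, and analytic in the noise;
\item for one value of the noise in its support, the map contracts towards a point;
\item for every initial point in the set, $D_\eta\mathsf S$ has dense range almost surely;
\item the noise has an expansion with Lipschitz densities, as in $\mathbf{(S2)}$.
\end{enumerate}
The first two are verified for the Navier--Stokes system in \cite{KNS20}, with zero as the distinguished value of the noise. The third is Lemma~\ref{lem:control}. As the invariant set we take the closure in $\mathsf H$ of the states attainable from the absorbing ball of $H^4$.

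\end{document}
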